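\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Qu}[Thm]{Question}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hb}{H_{b}}
\newcommand{\Hcb}{H_{cb}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\scl}{\mathbf{scl}}
\DeclareMathOperator{\rl}{\mathbf{rl}}
\DeclareMathOperator{\srl}{\mathbf{srl}}
\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator{\Inv}{Inv}
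\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Reflection length and buildings]{Reflection length and bounded cohomology of groups acting on buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a locally compact group acting properly and strongly transitively on a locally finite building has the same real bounded cohomology as its Weyl group, in every degree. This applies to all complete Kac--Moody groups over finite fields. We also show that reflection length describes the bi-invariant geometry of every group with a BN-pair, and we determine all quasimorphisms of Kac--Moody lattices.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{reflection length} $\rl$ of a Coxeter group $W$ is the word length with respect to the set of all reflections. It is bounded when $W$ is finite or affine \cite{MP}, and Duszenko used quasimorphisms to show that it is unbounded when $W$ has a component of indefinite type \cite{Dus}. Fournier-Facio, Lotz and Marquis introduced its stabilisation $\srl$, related it to the stable commutator length $\scl$, and determined on which cyclic subgroups $\rl$ is bounded \cite{FLM}.

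The same division appears for groups acting on buildings, of which Coxeter groups are the Weyl groups. In indefinite type, Caprace and Fujiwara constructed infinitely many independent quasimorphisms on Kac--Moody groups, and so found finitely presented simple groups with unbounded $\scl$ \cite{CF}. In affine type, the real bounded cohomology of a strongly transitive group vanishes in all positive degrees. This is due to Bucher and Monod for trees \cite{BuM}, and to Monod in general \cite{Mon24}.

Our main result contains both phenomena, and identifies the answer for buildings of every type. Throughout, Coxeter systems have finite rank, cohomology has trivial real coefficients, and \emph{strongly transitive} refers to the complete system of apartments.

\begin{thmA}
\label{thm main}
Let $G$ be a locally compact group acting continuously, properly and strongly transitively on a locally finite building of type $(W,S)$. Then restriction to the stabiliser of an apartment induces an isomorphism
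\[
\Hcb^n(G) \cong \Hb^n(W) \qquad \text{for all } n \geq 0.
\]
\end{thmA}

The hypotheses hold for all complete Kac--Moody groups over finite fields (Lemma \ref{lem KM}), whose continuous bounded cohomology is therefore independent of the field. If $W$ is affine then it is amenable, and we recover Monod's theorem. If $W$ has an indefinite component, then $\Hcb^n(G)$ is infinite-dimensional for $n = 2$ and $n=3$ (Corollary \ref{cor nonvanishing}). Moreover, $\Hb^n(W)$ is a direct summand of the bounded cohomology of a split Kac--Moody group over any field (Proposition \ref{prop summand}).

There is a metric counterpart, which gives a new meaning to reflection length. Let $G$ be a group with a BN-pair and Weyl group $W$. The \emph{Bruhat map} $\pi \colon G \to W$ sends $BwB$ to $w$. Let $\|g\|$ be the least number of factors needed to write $g$ as a product of elements of spherical parabolic subgroups, that is, of conjugates of the groups $BW_JB$ with $W_J$ finite. For a complete Kac--Moody group over a finite field this is, up to a constant factor, the largest conjugation-invariant norm that is bounded on compact sets. Write $d_R(u,v) = \rl(u^{-1}v)$, and let $\nu < \infty$ be the maximal number of pairwise crossing walls of $W$.

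\begin{thmA}
\label{thm metric}
Let $G$ be a group with a BN-pair of type $(W,S)$, and let $g, h \in G$.
\begin{enumerate}
    \item We have $d_R(\pi(gh), \pi(g)\pi(h)) \leq \nu$, and
    \[
    \frac{\rl(\pi(g))}{3\nu + |S|} \leq \|g\| \leq \rl(\pi(g)) + 1.
    \]
    In particular $\pi \colon (G, \|\cdot\|) \to (W, \rl)$ is a quasi-isometry.
    \item There exists $w \in W$ such that $\{d_R(\pi(g^m), w^m)\}_{m \geq 1}$ is bounded.
    \item The sequence $\|g^m\|$ is bounded if $\srl(w) = 0$, and grows linearly otherwise.
\end{enumerate}
\end{thmA}

We call an element $w$ as in (2) a \emph{Weyl representative} of $g$. The criterion of \cite{FLM} in terms of products of involutions (Theorem \ref{thm FLM}) now decides which cyclic subgroups of $G$ are bounded.

A minimal Kac--Moody group acts on two buildings, so each of its elements has two Weyl representatives. These determine the values of all homogeneous quasimorphisms. We write $Q(\cdot)$ for the space of such quasimorphisms.

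\begin{thmA}
\label{thm lattice}
Let $\Gamma$ be a split minimal Kac--Moody group over $\FF_q$, modulo its centre, with infinite Weyl group $W$ and $q \geq |S|$. For $g \in \Gamma$, let $w_+$ and $w_-$ be Weyl representatives for the two BN-pairs of $\Gamma$.
\begin{enumerate}
    \item There is an injection $\Hb^n(W \times W) \to \Hb^n(\Gamma)$ for every $n$. It is an isomorphism for $n \leq 3$.
    \item The formula $\Phi(g) = \varphi_+(w_+) + \varphi_-(w_-)$ defines an isomorphism $(\varphi_+, \varphi_-) \mapsto \Phi$ from $Q(W) \oplus Q(W)$ to $Q(\Gamma)$.
    \item For all $g \in \Gamma$,
    \[
    \frac{\max\{\scl_W(w_+), \scl_W(w_-)\}}{2\nu + 2} \leq \scl_\Gamma(g) \leq 2\big(\scl_W(w_+) + \scl_W(w_-)\big).
    \]
\end{enumerate}
\end{thmA}

Theorem \ref{thm main} rests on the following property of buildings.

\begin{thmA}
\label{thm cover}
Let $A$ be an apartment and $c$ a chamber in any building of type $(W,S)$. Then $A$ is covered by at most $K = 1 + \nu + \dots + \nu^\nu$ apartments containing $c$.
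\end{thmA}

In a Euclidean building, bounds of this kind come from the finiteness of the Weyl group at infinity, which has no analogue in general. Instead, we study the creases of the retraction centred at $c$. We show that they cut $A$ into convex regions with at most $\nu$ sides each, and that a minimal gallery meets at most $\nu$ creases. The second bound is a geometric form of the theorem of Chen and Hu on Lusztig's $a$-function \cite{CH}, and we include a short proof.

From Theorem \ref{thm cover} we deduce that the \emph{flatmate complex} of every building is uniformly acyclic (Theorem \ref{thm flatmate}). For Euclidean buildings this is the flatmate conjecture of Bucher and Monod, proved in \cite{Mon24}. The use of this complex to compute bounded cohomology, and the use of nerves to control it, are ideas from \cite{BuM, Mon24}.

\medskip

\paragraph{\bf{Outline.}} Section \ref{sec prelim} collects what we need on Coxeter groups, buildings and bounded cohomology. We prove Theorem \ref{thm cover} in Section \ref{sec folding}, and Theorem \ref{thm main} in Section \ref{sec flatmates}. Section \ref{sec bruhat} treats the Bruhat map and Theorem \ref{thm metric}, and Section \ref{sec lattices} contains the proof of Theorem \ref{thm lattice}.

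\section{Preliminaries}
\label{sec prelim}

\subsection{Coxeter groups}

Let $(W,S)$ be a Coxeter system with $S \neq \emptyset$ and word length $\ell$. Let $\Phi^+$ be the set of positive roots in its geometric representation, and $(\cdot, \cdot)$ the invariant bilinear form, normalised so that roots have norm $1$. A generator $s$ with simple root $\alpha$ acts by $s\beta = \beta - 2(\alpha, \beta)\alpha$, and permutes $\Phi^+ \setminus \{\alpha\}$.

We view the elements of $W$ as chambers, and identify walls with positive roots. The walls separating $1$ from $w$ form the set
\[
\Inv(w) = \{\beta \in \Phi^+ \mid w^{-1}\beta \notin \Phi^+\}.
\]
This set contains every root that is a non-negative combination of its elements.

Two distinct walls \emph{cross} if each of the four quadrants that they define contains a chamber. For $\beta, \gamma \in \Phi^+$ we write $\beta \succeq \gamma$ if every $\Inv(w)$ that contains $\beta$ also contains $\gamma$. This is the \emph{dominance order}. Its restriction to $\Phi^+ \setminus \{\alpha\}$ is preserved by $s$. The following is standard, see \cite{BH} or \cite[Sections 4.5 and 4.7]{BB}.

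\begin{Lem}
\label{lem roots}
Let $\beta, \gamma \in \Phi^+$. They cross if and only if $|(\beta, \gamma)| < 1$. They are comparable for $\succeq$ (possibly equal) if and only if $(\beta, \gamma) \geq 1$. If $(\beta, \gamma) \leq -1$, then no $\Inv(w)$ contains both.
\end{Lem}

Niblo and Reeves proved that sets of pairwise crossing walls have bounded size \cite{NR}. We denote the maximal size by $\nu$.

The metric $d_R$ is bi-invariant, and $\rl \leq \ell$. On a finite standard parabolic subgroup $W_J$ we have $\rl \leq |J|$ \cite{Car}. The \emph{stable reflection length} is $\srl(w) = \lim_m \rl(w^m)/m$. We refer to \cite{FLM} for the parabolic closure $\Pc(w)$ and for straight parts.

\begin{Thm}[{\cite{FLM}}]
\label{thm FLM}
Let $w \in W$, and write $w = w_1 \cdots w_r$ according to the irreducible components $P_1, \dots, P_r$ of $\Pc(w)$. If the straight part of $w_i$ is a product of two involutions whenever $P_i$ is of indefinite type, then $\{\rl(w^m)\}_{m \geq 1}$ is bounded. Otherwise $\srl(w) > 0$.
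\end{Thm}

\subsection{Buildings}

We follow \cite{AB}. A building of type $(W,S)$ is a set $X$ of chambers with a Weyl distance $\delta \colon X \times X \to W$. \emph{Isometries} are maps preserving $\delta$, and all group actions are by isometries. An \emph{apartment} is any isometric image of $W$, where $\delta(u,v) = u^{-1}v$. The isometries of $W$ are the left translations.

Any two chambers lie in an apartment, and apartments are convex: they contain every minimal gallery between two of their chambers. We also use the following facts.

\begin{enumerate}
    \item[(B1)] If $\delta(x,c) = w$ and $\delta(x',x) = s \in S$, then $\delta(x',c) \in \{sw, w\}$. If moreover $\ell(sw) > \ell(w)$, then $\delta(x',c) = sw$.
    \item[(B2)] A subset of $X$ that is isometric to a subset of $W$ lies in an apartment \cite[Theorem 5.73]{AB}.
    \item[(B3)] For any two apartments $A, A'$ there is an isometry $A' \to A$ that maps $R \cap A'$ to $R \cap A$ for every residue $R$ meeting both \cite[Proposition 4.101]{AB}.
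\end{enumerate}

Let $V$ be the set of spherical residues of $X$, including the chambers themselves. Let $V(A) \subset V$ consist of those that meet the apartment $A$. The \emph{Davis realisation} $|X|$ is the order complex of $V$, and $|A|$ is the subcomplex spanned by $V(A)$. It has a complete piecewise Euclidean $\CAT(0)$ metric with finitely many shapes of cells, for which every $|A|$ is convex \cite[Chapter 18]{Dav}. The isometry in (B3) fixes $|A| \cap |A'|$ pointwise.

An action is \emph{strongly transitive} if it is transitive on pairs $(c, A)$ with $c \in A$. Equivalently, every isometry between two apartments is induced by a group element.

A split minimal Kac--Moody group over $\FF_q$ acts chamber-transitively on two locally finite buildings $X_+$ and $X_-$ \cite[Chapter 8]{AB}. The closure $G_\pm$ of its image in $\Aut(X_\pm)$ is a \emph{complete Kac--Moody group}. It is locally compact and compactly generated, and acts properly. Since we use all apartments, and not only those coming from the BN-pair, we record the following.

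\begin{Lem}
\label{lem KM}
The group $G_\pm$ acts strongly transitively on $X_\pm$.
\end{Lem}

\begin{proof}
Let $A$ be the standard apartment, let $c \in A$, and let $A'$ be any apartment containing $c$. By chamber-transitivity, it suffices to move $A'$ to $A$ while fixing $c$. Enumerate the chambers of $A'$ as $c = x_1, x_2, \dots$, so that each one after the first is adjacent to an earlier one. The stabiliser of $c$ is compact, so it is enough to move $x_1, \dots, x_k$ into $A$, for every $k$.

By induction we may assume that $x_1, \dots, x_{k-1} \in A$ and $x_k \notin A$. Let $P$ be a panel containing $x_k$ and some $x_j$ with $j < k$, and write $P \cap A = \{x_j, y\}$. The convex set $A \cap A'$ contains $x_j$ but not $y$. So it lies in the half-apartment of $A$ that contains $x_j$ but not $y$. The corresponding root group fixes this half-apartment, and is transitive on $P \setminus \{x_j\}$. One of its elements therefore fixes $x_1, \dots, x_{k-1}$ and sends $x_k$ to $y$.
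\end{proof}

\subsection{Bounded cohomology}

We use three facts from \cite[Sections 7.4, 8.5 and 8.6]{Mon01}. Let $G$ be a locally compact group.

\begin{enumerate}
    \item[(C1)] Suppose that $G$ acts on a non-empty set $Y$ with compact open stabilisers. Then any orbit map identifies the cohomology of $\ell^\infty(Y^{\bullet + 1})^G$ with $\Hcb^\bullet(G)$.
    \item[(C2)] Taking the quotient by a closed amenable normal subgroup induces an isometric isomorphism on $\Hcb^\bullet$.
    \item[(C3)] Restriction to a lattice is injective and isometric.
\end{enumerate}

For a simplicial complex $Y$, let $Y_n$ be the set of $(n+1)$-tuples of vertices that span a simplex, with repetitions allowed. Let $C_n(Y)$ be the real vector space with basis $Y_n$, equipped with the $\ell^1$-norm, and augment this chain complex by $C_{-1}(Y) = \RR$. We call a map of complexes \emph{bounded} if it is bounded in each degree. We call $Y$ \emph{uniformly acyclic} if $C_\bullet(Y)$ has a bounded chain contraction. For instance, the full simplex on a non-empty set is uniformly acyclic, by coning.

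\begin{Lem}
\label{lem comparison}
Let $G$ act on simplicial complexes $Y$ and $Z$ with open vertex stabilisers. Suppose that the vertex stabilisers of $Y$ are compact, and that $Z$ is uniformly acyclic. Then there is a bounded equivariant chain map $C_\bullet(Y) \to C_\bullet(Z)$ that is the identity in degree $-1$. It is unique up to bounded equivariant chain homotopy.
\end{Lem}

\begin{proof}
Let $h$ be a bounded contraction of $C_\bullet(Z)$, and suppose that the map $f$ is defined in degrees below $n$. Let $\sigma$ range over orbit representatives in $Y_n$. The cycle $f(\partial \sigma)$ is invariant under the compact group $G_\sigma$. The chain $hf(\partial \sigma)$ has open stabiliser, so its $G_\sigma$-orbit is finite. Define $f(\sigma)$ as the average of this orbit, and extend equivariantly. Then $\partial f(\sigma) = f(\partial\sigma)$, and the norm of $f(\sigma)$ is bounded independently of $\sigma$.

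A homotopy $k$ between two such maps $f, f'$ is built in the same way, starting from the cycle $f(\sigma) - f'(\sigma) - k(\partial \sigma)$.
\end{proof}

For quasimorphisms we refer to \cite[Chapter 2]{Cal}. We write $D(\varphi)$ for the defect of $\varphi$, and $[d\varphi]$ for the class of its coboundary in $\Hb^2$. Homogenisation at most doubles the defect. If $\varphi$ is homogeneous, then it vanishes on torsion elements, and
\begin{equation}
\label{eq defect}
\|[d\varphi]\| \leq D(\varphi) \leq 2 \|[d\varphi]\|.
\end{equation}
In a group with finite abelianisation, Bavard duality states that $\scl(g)$ is the supremum of $|\varphi(g)|/2D(\varphi)$ over all non-zero homogeneous quasimorphisms $\varphi$ (and is zero if there are none).

\subsection{Two questions}

For Kac--Moody lattices our results are complete only in low degrees. Let $\Gamma$ be as in Theorem \ref{thm lattice}, with Bruhat maps $\pi_+$ and $\pi_-$.

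\begin{Qu}
Is the injection $\Hb^n(W \times W) \to \Hb^n(\Gamma)$ onto for $n \geq 4$?
\end{Qu}

\begin{Qu}
Give $\Gamma$ the word norm defined by the conjugates of a finite generating set. Is $(\pi_+, \pi_-) \colon \Gamma \to (W \times W, \rl)$ a quasi-isometry?
\end{Qu}

\section{Folding an apartment}
\label{sec folding}

Fix an apartment $A$, identified with $W$, and a chamber $c \in X$. For $x \in A$ we set
\[
p(x) = x \, \delta(x,c) \in W.
\]
This is the position in $A$ that $c$ appears to have when seen from $x$. For finite $W$, the values of $p$ form a Coxeter matroid \cite{BGW}. Our aim is to bound the number of values, for every $W$.

\begin{Lem}
\label{lem fold}
Let $x, x' \in A$ be adjacent across a wall $H$, with reflection $r_H$. If $p(x') \neq p(x)$, then $H$ separates $x$ from $p(x)$, and $p(x') = r_H \, p(x)$.
\end{Lem}

\begin{proof}
Write $x' = xs$ and $w = \delta(x,c)$. If $\delta(x',c) = sw$, then $p(x') = p(x)$. So by (B1) we have $\delta(x',c) = w$ and $\ell(sw) < \ell(w)$. The equality gives $p(x') = (xsx^{-1})p(x)$. The inequality says that the wall between $1$ and $s$ separates $1$ from $w$, and we translate this statement by $x$.
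\end{proof}

We call a step from $x$ to an adjacent chamber $x'$ a \emph{fold} if $p(x') \neq p(x)$. The non-empty fibres $A_z = p^{-1}(z)$ are the \emph{regions}. A wall \emph{borders} $A_z$ if it lies between a chamber of $A_z$ and an adjacent chamber of $A \setminus A_z$.

\begin{Prop}
\label{prop regions}
Each region is the intersection of $A$ with an apartment containing $c$, and is bordered by at most $\nu$ walls.
\end{Prop}

\begin{proof}
If $c \in A$ then $p$ is constant, so assume that $c \notin A$. The map $A_z \cup \{c\} \to W$ that is the identity on $A_z$ and sends $c$ to $z$ preserves $\delta$. By (B2), there is an apartment $A'$ containing $A_z$ and $c$. Pick $x \in A_z$. For $y \in A \cap A'$, computing in $A'$ gives
\[
\delta(y,c) = \delta(y,x)\delta(x,c) = y^{-1}z.
\]
Thus $A_z = A \cap A'$. In particular $A_z$ is convex.

Let $H$ border $A_z$. By convexity $A_z$ lies on one side of $H$, which we call the inside. By Lemma \ref{lem fold}, the chamber $z$ is outside $H$. Now let $H'$ be another wall bordering $A_z$. The chambers of $A_z$ are inside both walls, and $z$ is outside both. A chamber adjacent to $A_z$ across $H$ is outside $H$ and inside $H'$, and the same holds with the roles exchanged. So $H$ and $H'$ cross.
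\end{proof}

Next we bound the number of folds along a minimal gallery. This number plays the role of the degree of a structure constant of the Hecke algebra, and the bound is essentially the main theorem of \cite{CH}. As in that paper, the plan is to produce one more pairwise crossing wall at each fold.

\begin{Lem}
\label{lem crossing}
Let $s \in S$ have simple root $\alpha$, and let $y, z \in W$ be such that $\alpha \in I = \Inv(y) \cap \Inv(z)$. Let $\cB \subset \Phi^+ \setminus \{\alpha\}$ be a set of pairwise crossing roots, such that $\beta \in \Inv(y)$ and $s\beta \in \Inv(z)$ for all $\beta \in \cB$. Then $I$ contains $|\cB| + 1$ pairwise crossing roots.
\end{Lem}

\begin{proof}
Let $\beta \in \cB$. The inversion sets of $1$, $s$, $y$ and $sz$ meet $\{\alpha, \beta\}$ in $\emptyset$, $\{\alpha\}$, $\{\alpha, \beta\}$ and $\{\beta\}$, respectively. So $\beta$ crosses $\alpha$, and hence so does $s\beta$. Since $s\beta = \beta - 2(\alpha,\beta)\alpha$, and inversion sets are closed under non-negative combinations,
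\begin{equation}
\label{eq signs}
(\alpha, \beta) \geq 0 \implies \beta \in I, \qquad (\alpha, \beta) \leq 0 \implies s\beta \in I.
\end{equation}
We will choose one of $\beta, s\beta$ for each $\beta \in \cB$, so that the chosen roots lie in $I$ and cross pairwise. Adding $\alpha$ to them will finish the proof.

For distinct $\beta, \gamma \in \cB$, draw an arrow $\beta \to \gamma$ if $\beta \succeq s\gamma$, or equivalently $s\beta \succeq \gamma$. By Lemma \ref{lem roots}, there is an arrow between $\beta$ and $\gamma$, in some direction, if and only if $(\beta, s\gamma) \geq 1$. The arrows have three properties.

\begin{enumerate}
    \item[(a)] \emph{If $\beta \to \gamma$, then both $\gamma$ and $s\gamma$ lie in $I$.} Indeed, $\beta \in \Inv(y)$ gives $s\gamma \in \Inv(y)$, and $s\beta \in \Inv(z)$ gives $\gamma \in \Inv(z)$. The other two memberships hold by hypothesis.
    \item[(b)] \emph{If $\beta \to \gamma$, then $(\alpha,\beta)(\alpha,\gamma) < 0$.} Indeed, $(\beta,\gamma) < 1$, while
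    \[
    1 \leq (\beta, s\gamma) = (\beta,\gamma) - 2(\alpha,\beta)(\alpha,\gamma).
    \]
    \item[(c)] \emph{If $\beta \to \gamma \to \varepsilon$, then $\varepsilon = \beta = s\gamma$.} Indeed, $\beta \succeq s\gamma \succeq \varepsilon$, and distinct elements of $\cB$ are incomparable.
\end{enumerate}

We treat each connected component of the resulting graph separately. Suppose first that it contains two distinct roots $\beta$ and $s\beta$. These are joined by arrows in both directions, and to no other vertex, because the elements of $\cB$ cross pairwise. Both lie in $I$ by (a), and we keep them.

In any other component, (c) shows that no vertex has both an incoming and an outgoing arrow. Call a vertex a \emph{source} if it has no incoming arrow. Along a path in the component, sources alternate with non-sources, and by (b) the sign of $(\alpha, \cdot)$ alternates as well. So either $(\alpha, \beta) \geq 0$ for all sources $\beta$ of the component, or $(\alpha,\beta) < 0$ for all of them. In the first case we keep every root of the component, and in the second case we apply $s$ to every root. The resulting roots lie in $I$: use \eqref{eq signs} for the sources, and (a) for the other vertices.

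Two roots that received the same treatment still cross. If $\beta$ was kept and $\gamma$ was replaced by $s\gamma$, then they belong to different components, so $(\beta, s\gamma) < 1$. Moreover $(\beta, s\gamma) > -1$, because both roots lie in $\Inv(y)$. So $\beta$ and $s\gamma$ are distinct and cross.
\end{proof}

\begin{Prop}
\label{prop folds}
A minimal gallery in $A$ has at most $\nu$ folds. In particular, $d_R(p(x), p(y)) \leq \nu$ for all $x, y \in A$.
\end{Prop}

\begin{proof}
Let $x_0, \dots, x_k = y$ be a minimal gallery. Let $m_i$ be the number of folds of $x_i, \dots, x_k$, and let $I_i$ be the set of walls that separate $x_i$ from both $y$ and $p(x_i)$. We show by descending induction that $I_i$ contains $m_i$ pairwise crossing walls. This is clear for $i = k$.

Let $H$ be the wall between $x_i$ and $x_{i+1}$. By minimality, $H$ separates $x_i$ from $y$, and $H \notin I_{i+1}$. If this step is not a fold, then $I_{i+1} \subset I_i$ and we are done.

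If it is a fold, translate so that $x_i = 1$ and $x_{i+1} = s$, and put $z = p(x_i)$. By Lemma \ref{lem fold}, we have $p(x_{i+1}) = sz$, and the root $\alpha$ of $H$ lies in $I_i = \Inv(y) \cap \Inv(z)$. A wall $\beta \in I_{i+1}$ differs from $\alpha$, and separates $s$ from both $y$ and $sz$. So $\beta \in \Inv(y)$ and $s\beta \in \Inv(z)$. Lemma \ref{lem crossing} now gives $m_{i+1} + 1 = m_i$ pairwise crossing walls in $I_i$.

Hence $m_0 \leq \nu$. The last assertion follows, since each fold multiplies $p$ by a reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cover}]
Form the graph on the set of regions, in which two regions are joined if they contain adjacent chambers. By Lemma \ref{lem fold}, every neighbour of $A_z$ is of the form $A_{r_H z}$ for a wall $H$ bordering $A_z$. So the graph has degree at most $\nu$, by Proposition \ref{prop regions}. By Proposition \ref{prop folds} it is connected, of diameter at most $\nu$. Therefore there are at most $1 + \nu + \dots + \nu^\nu$ regions, and each of them lies in an apartment containing $c$.
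\end{proof}

\section{Flatmates and bounded cohomology}
\label{sec flatmates}

\begin{Def}
The \emph{flatmate complex} $\cF$ of a building $X$ is the simplicial complex with vertex set $V$, whose simplices are the finite subsets of the sets $V(A)$, as $A$ ranges over all apartments.
\end{Def}

\begin{Thm}
\label{thm flatmate}
The flatmate complex of every building is uniformly acyclic. In each degree, the norm of the contraction is bounded in terms of $(W,S)$ alone.
\end{Thm}

The key step is the following consequence of Theorem \ref{thm cover}.

\begin{Lem}
\label{lem small}
For every $k \geq 1$ there is $m = m(k, \nu)$ such that each subcomplex of $\cF$ with at most $k$ vertices lies in a contractible subcomplex of $\cF$ with at most $m$ vertices.
\end{Lem}

\begin{proof}
We use the nerve theorem \cite[Theorem 10.6]{Bj}: if a simplicial complex is covered by finitely many subcomplexes whose non-empty intersections are all contractible, then it is homotopy equivalent to the nerve of the cover. It applies to the subcomplexes $|A|$, since their intersections are convex.

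Let $L$ be a non-empty subcomplex with at most $k$ vertices. Choose a family $\cU_0$ of at most $2^k$ apartments, such that each simplex of $L$ lies in $V(A)$ for some $A \in \cU_0$. Fix a chamber $c$. By Theorem \ref{thm cover}, there is a family $\cU_1$ of at most $2^kK$ apartments containing $c$ that covers every member of $\cU_0$. Put $\cU = \cU_0 \cup \cU_1$. Every simplex of $|A|$ is a chain of residues containing a common chamber of $A$, so
\[
\bigcup_{A \in \cU} |A| = \bigcup_{A \in \cU_1} |A|.
\]
Call this complex $Y$. The nerve of the cover on the right is a simplex, so $Y$ is contractible. Hence the nerve of the cover on the left is contractible too.

Let $V_0$ consist of the vertices of $L$, together with one vertex from each non-empty intersection of subcomplexes $|A|$ with $A \in \cU$. Let $L' \subset \cF$ be the union of the full simplices on the sets $V_0 \cap V(A)$, for $A \in \cU$. Then $L \subset L'$. These simplices cover $L'$, and their non-empty intersections are simplices. By the choice of $V_0$, this cover has the same nerve as $\{|A|\}_{A \in \cU}$. So $L'$ is contractible, and it has at most $k + 2^{2^k(K+1)}$ vertices.
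\end{proof}

\begin{proof}[Proof of Theorem \ref{thm flatmate}]
We define a contraction $h$ inductively, so that for $\sigma \in \cF_n$ both the norm of $h(\sigma)$ and the number of vertices that it involves are bounded in terms of $n$ and $\nu$. Let $h(1)$ be any vertex, where $1 \in C_{-1}(\cF)$.

For $\sigma \in \cF_n$, the chain $\zeta = \sigma - h(\partial \sigma)$ is a cycle. By induction it has bounded norm and involves a bounded number of vertices. By Lemma \ref{lem small}, it is supported on a contractible subcomplex $L'$ with a bounded number of vertices. There are finitely many possibilities for $L'$ up to isomorphism, and $C_n(L')$ is finite-dimensional. So $\zeta$ is the boundary of a chain in $L'$ of bounded norm, which we take as $h(\sigma)$.
\end{proof}

Fix an apartment $A = W$. Given $\sigma \in \cF_n$, choose an apartment $A'$ containing it and an isometry $A' \to A$. By (B3), the $W$-orbit of the image of $\sigma$ in $V(A)^{n+1}$ does not depend on these choices. So every $W$-invariant cochain on $V(A)$ extends to $\cF$, and we obtain a map of cochain complexes
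\[
e \colon \ell^\infty(V(A)^{\bullet+1})^W \to \ell^\infty(\cF_\bullet)^{\Aut(X)}.
\]
By (C1), the complex on the left computes $\Hb^\bullet(W)$.

\begin{proof}[Proof of Theorem \ref{thm main}]
Spherical residues are finite, so $G$ acts on $V$ with compact open stabilisers. Let $N$ be the stabiliser of $A$. It surjects onto $W$ with compact kernel, so $\Hcb^\bullet(N) = \Hb^\bullet(W)$ by (C2). By (C1), the restriction $\Hcb^\bullet(G) \to \Hcb^\bullet(N)$ is induced by the composition of the restriction maps
\[
\ell^\infty(V^{\bullet+1})^G \longrightarrow \ell^\infty(\cF_\bullet)^G \longrightarrow \ell^\infty(V(A)^{\bullet+1})^W.
\]

Both $\cF$ and the full simplex on $V$ are uniformly acyclic. By Lemma \ref{lem comparison}, the inclusion of one into the other has a bounded equivariant chain homotopy inverse. So the first map is an isomorphism in cohomology.

The second map is injective, because $G$ is transitive on apartments. It is surjective, because $e$ is a right inverse.
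\end{proof}

\begin{Cor}
\label{cor nonvanishing}
Let $G$ be as in Theorem \ref{thm main}. If $W$ has no component of indefinite type, then $\Hcb^n(G) = 0$ for all $n \geq 1$. Otherwise $\Hcb^2(G)$ and $\Hcb^3(G)$ are infinite-dimensional.
\end{Cor}

\begin{proof}
In the first case $W$ is virtually abelian, hence amenable. In the second case $W$ retracts onto an irreducible Coxeter group of indefinite type. Such a group is acylindrically hyperbolic (see \cite[Section 2]{FLM}), so its bounded cohomology is infinite-dimensional in degrees $2$ and $3$ \cite{HO, FPS}.
\end{proof}

One half of Theorem \ref{thm main} needs neither properness nor local finiteness.

\begin{Prop}
\label{prop summand}
Let $G$ be a discrete group acting on a building of type $(W,S)$. Suppose that some subgroup $N$ stabilises an apartment, and induces $W$ on it with amenable kernel. Then $\Hb^n(W)$ is a direct summand of $\Hb^n(G)$ for all $n$. This applies to split minimal Kac--Moody groups over any field.
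\end{Prop}

\begin{proof}
Apply Lemma \ref{lem comparison} to the full simplex on $G$ and to $\cF$. Combining the resulting chain map with $e$ gives a map $\Hb^n(W) \to \Hb^n(G)$. By the uniqueness in Lemma \ref{lem comparison}, the restriction of the chain map to $N$ is homotopic to an orbit map $N \to V(A)$. So the composition $\Hb^n(W) \to \Hb^n(G) \to \Hb^n(N)$ is the pullback along $N \to W$, which is an isomorphism by (C2). In a Kac--Moody group we take the subgroup $N$ of the BN-pair, for which the kernel is the torus.
\end{proof}

\section{The Bruhat map}
\label{sec bruhat}

Let $G$ be any group acting on a building $X$ of type $(W,S)$. Fix a chamber $c_0$ and set $\pi(g) = \delta(c_0, gc_0)$, so that $\pi(g^{-1}) = \pi(g)^{-1}$. For the building $G/B$ of a BN-pair and $c_0 = B$, this is the Bruhat map.

\begin{Lem}
\label{lem quasi hom}
We have $d_R(\pi(gh), \pi(g)\pi(h)) \leq \nu$ for all $g, h \in G$. Consequently, if $\varphi \in Q(W)$, then $\varphi \circ \pi$ is a quasimorphism of defect at most $(\nu+1)D(\varphi)$.
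\end{Lem}

\begin{proof}
Choose an apartment containing $c_0$ and $gc_0$, and identify it with $W$ so that $c_0 = 1$. Then $gc_0 = \pi(g)$. Let $p$ be the function of Section \ref{sec folding} for the chamber $c = ghc_0$. We have $p(c_0) = \pi(gh)$ and $p(gc_0) = \pi(g)\pi(h)$, so Proposition \ref{prop folds} gives the first claim.

Since $\varphi$ vanishes on reflections, it is $D(\varphi)$-Lipschitz for $d_R$. This gives the second claim.
\end{proof}

Marquis attached a straight conjugacy class of $W$ to every automorphism of a building \cite{Mar}. We only need the following coarse version of his construction.

\begin{Lem}
\label{lem representative}
For every $g \in G$ there is $w \in W$ such that $\{d_R(\pi(g^m), w^m)\}_{m \geq 1}$ is bounded.
\end{Lem}

\begin{proof}
Since $|X|$ has finitely many shapes of cells, $g$ is semisimple \cite{Bri}. So there is a point $x \in |X|$ that is fixed by $g$ or lies on an axis of $g$. The carrier of $x$ is a chain of spherical residues. Let $R$ be the smallest one, let $J$ be its type, and pick a chamber $c \in R$.

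For $n \geq 1$, choose an apartment $A_n$ such that $|A_n|$ contains $x$ and $g^nx$. By convexity it contains $g^mx$ for $0 \leq m \leq n$. Identify $A_n$ with $W$ so that $1 \in R$. Composing $g$ with the isometry $gA_n \to A_n$ of (B3) gives an isometry of $A_n$, which is left multiplication by some $w_n \in W$. For $0 \leq m < n$ the point $g^{m+1}x$ lies in $|gA_n| \cap |A_n|$, so $w_n$ sends $g^mx$ to $g^{m+1}x$. Hence the chamber $w_n^m$ lies in $g^mR$, and therefore
\[
\delta(c, g^mc) \in W_J w_n^m W_J \qquad \text{for } 0 \leq m \leq n.
\]
Taking $m = 1$ shows that the elements $w_n$ lie in a finite set. If $w$ occurs infinitely often among them, then $\delta(c, g^mc) \in W_J w^m W_J$ for all $m$.

Finally, by (B1), replacing $c$ with $c_0$ multiplies $\delta(c, g^mc)$ on both sides by elements of bounded length. We conclude since $d_R$ is bi-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm metric}]
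(1) The first inequality is Lemma \ref{lem quasi hom}. Write $\pi(g)$ as a product of $k = \rl(\pi(g))$ reflections. Each of them lifts to an element $n_i \in N$ that lies in a conjugate of some $B \cup BsB$. By the Bruhat decomposition $g = b n_1 \cdots n_k b'$ with $b, b' \in B$, so
\[
g = (bn_1b^{-1}) \cdots (bn_kb^{-1})(bb').
\]
Hence $\|g\| \leq k + 1$.

Conversely, let $f = huh^{-1}$, where $u \in BW_JB$ and $W_J$ is finite. By Lemma \ref{lem quasi hom}, $\pi(f)$ is within distance $2\nu$ of $\pi(h)\pi(u)\pi(h)^{-1}$, which has reflection length at most $|S|$. So $\rl(\pi(f)) \leq 2\nu + |S|$. If $g$ is a product of $k$ such elements, the same lemma gives $\rl(\pi(g)) \leq k(3\nu + |S|)$.

The map $\pi$ is onto, and $d_R(\pi(g), \pi(h))$ differs from $\rl(\pi(g^{-1}h))$ by at most $\nu$. So $\pi$ is a quasi-isometry.

(2) This is Lemma \ref{lem representative}.

(3) By (1) and (2), the sequences $\|g^m\|$ and $\rl(w^m)$ agree up to multiplicative and additive constants. Now apply Theorem \ref{thm FLM}.
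\end{proof}

\section{Kac--Moody lattices}
\label{sec lattices}

Let $\Gamma$ be as in Theorem \ref{thm lattice}. Since $q \geq |S|$, the series $\sum_{w \in W} q^{-\ell(w)}$ converges, and so $\Gamma$ is a lattice in $G_+ \times G_-$ by a theorem of R\'emy \cite{Rem}. Its projections to the two factors are dense by definition. We combine Theorem \ref{thm main} with the following result.

\begin{Thm}[Burger--Monod \cite{BM}, Monod \cite{Mon10}]
\label{thm BM}
Let $\Lambda$ be a lattice with dense projections in a product $G_1 \times G_2$ of compactly generated, second countable, locally compact groups. Then the restriction $\Hcb^n(G_1 \times G_2) \to \Hb^n(\Lambda)$ is an isomorphism for $n \leq 3$. Moreover, the projections induce an isomorphism $\Hcb^2(G_1) \oplus \Hcb^2(G_2) \to \Hb^2(\Lambda)$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{thm lattice}]
(1) The apartments of the building $X_+ \times X_-$ are products of apartments. So by Lemma \ref{lem KM}, the group $G_+ \times G_-$ acts on it properly and strongly transitively. Theorem \ref{thm main} gives $\Hcb^n(G_+ \times G_-) \cong \Hb^n(W \times W)$, and we conclude by (C3) and Theorem \ref{thm BM}.

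(2) The group $W$ acts properly on the contractible complex $|A|$ with contractible quotient, so $H^1(W;\RR) = H^2(W;\RR) = 0$. Hence $\varphi \mapsto [d\varphi]$ is an isomorphism $Q(W) \to \Hb^2(W)$.

For $\varphi \in Q(W)$, the function $\varphi \circ \pi_\pm$ is a locally constant quasimorphism on $G_\pm$, by Lemma \ref{lem quasi hom}. Let $N_\pm$ be the stabiliser in $G_\pm$ of the standard apartment. The restriction of $\pi_\pm$ to $N_\pm$ is the quotient map to $W$. So $[d\varphi] \mapsto [d(\varphi \circ \pi_\pm)]$ is the inverse of the isomorphism of Theorem \ref{thm main}. By Theorem \ref{thm BM}, the map
\[
Q(W) \oplus Q(W) \to \Hb^2(\Gamma), \qquad (\varphi_+, \varphi_-) \mapsto [d(\varphi_+ \circ \pi_+ + \varphi_- \circ \pi_-)]
\]
is an isomorphism.

The group $\Gamma$ is generated by finitely many elements of finite order. So it has finite abelianisation, and $Q(\Gamma) \to \Hb^2(\Gamma)$ is injective. It follows that every $\Phi \in Q(\Gamma)$ is the homogenisation of $\varphi_+ \circ \pi_+ + \varphi_- \circ \pi_-$, for a unique pair $(\varphi_+, \varphi_-)$. Since $\varphi_\pm$ is homogeneous and Lipschitz for $d_R$, the value of this homogenisation at $g$ is $\varphi_+(w_+) + \varphi_-(w_-)$.

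(3) For $\varphi \in Q(W)$, the homogenisation of $\varphi \circ \pi_\pm$ has defect at most $(2\nu+2)D(\varphi)$, and takes the value $\varphi(w_\pm)$ at $g$. The lower bound follows from Bavard duality.

For the upper bound, let $\Phi \in Q(\Gamma)$ correspond to $(\varphi_+, \varphi_-)$. By (C3), the class $[d\Phi]$ is the restriction of a class on $G_+ \times G_-$ with the same norm. Restricting that class to the subgroup $N_\pm$ gives the pullback of $[d\varphi_\pm]$. By (C2) we get $\|[d\varphi_\pm]\| \leq \|[d\Phi]\|$, so $D(\varphi_\pm) \leq 2D(\Phi)$ by \eqref{eq defect}. Bavard duality in $W$ now gives
\[
|\Phi(g)| \leq |\varphi_+(w_+)| + |\varphi_-(w_-)| \leq 4D(\Phi)\big(\scl_W(w_+) + \scl_W(w_-)\big),
\]
and Bavard duality in $\Gamma$ concludes the proof.
\end{proof}

\begin{Rem}
By (3), a spectral gap for $\scl$ passes from $W$ to $\Gamma$. Such a gap exists when $W$ is hyperbolic \cite{CalF}. For instance, let $W$ be the $(4,4,4)$ triangle group, and take the simply connected Kac--Moody group over a large finite field. Then $\Gamma$ is finitely presented \cite{AM} and simple \cite{CR}, and $\scl_\Gamma$ is unbounded and has a spectral gap.
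\end{Rem}

\end{document}
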